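\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3.4cm,bottom=3.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[The uniqueness threshold for stochastic Lagrangian trajectories]{The sharp threshold for almost everywhere uniqueness of stochastic Lagrangian trajectories of Euler flows}
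\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all exponents $(p,r)$ for which every weak solution $v\in L^r_tL^p$ of the Euler equations on $\T$, $d\ge2$, has stochastic Lagrangian trajectories that are unique in law from almost every point. They are given by
\[
p>d,\qquad r\ge2,\qquad \tfrac dp+\tfrac1r\le1 .
\]
In this range, which goes well beyond the Ladyzhenskaya--Prodi--Serrin condition, uniqueness holds for every divergence-free drift and among all weak solutions of the SDE. For every other pair, including the critical endpoint $L^\infty_tL^d$, we construct an Euler flow for which uniqueness in law fails from every starting point. One flow in $L^\infty_tL^d$ even allows the particle to pass from any initial law to any terminal law. For the Navier--Stokes equations we obtain non-uniqueness from every point whenever $\min(p,r)<2$.
\end{abstract}

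\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$, $T>0$ and $\T=\R^d/\mathbb Z^d$. We consider a particle with diffusivity $\kappa\in[0,1]$,
\begin{equation}\label{sde}
\mathrm dX_t=v(t,X_t)\dif t+\sqrt{2\kappa}\dif W_t,\qquad t\in[0,T],
\end{equation}
carried by a solution of the Euler ($\nu=0$) or Navier--Stokes ($0<\nu\le1$) equations
\begin{equation}\label{ns}
\partial_tv+\dv(v\otimes v)-\nu\Delta v+\nabla\pi=0,\qquad \dv v=0.
\end{equation}
A weak solution of \eqref{ns} is a distributional solution in $L^2_{t,x}$. Those constructed below remain solutions when extended by zero to all $t\in\R$, so they have zero initial data.

\begin{definition}
Let $v$ be a Borel vector field. A (stochastic Lagrangian) trajectory of $v$ is a continuous adapted process $X$, on some filtered probability space carrying a Brownian motion $W$, such that almost surely $\int_0^T|v(t,X_t)|\dif t<\infty$ and \eqref{sde} holds. A solution of the Fokker--Planck equation
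\begin{equation}\label{fpe}
\partial_t\mu-\kappa\Delta\mu+\dv(v\mu)=0
\end{equation}
is a weakly continuous curve of probability measures with $\iint|v|\dif\mu_t\dif t<\infty$ which satisfies \eqref{fpe} in distributions.
\end{definition}

For $\kappa>0$ and $v\in L^r_tL^p$ with $\frac dp+\frac2r<1$, equation \eqref{sde} is well posed by the work of Krylov and R\"ockner \cite{KR05}. L\"u, R\"ockner and Zhu \cite[Theorem 1.7]{LRZ25} constructed solutions of \eqref{ns} in $L^r_tL^p$, for
\begin{equation}\label{old}
\tfrac1p+\tfrac1r>1\qquad\text{or}\qquad p<2,
\end{equation}
whose trajectories are not unique in law from a set of starting points of positive measure. L\"u and R\"ockner \cite{LR25} later reached $\frac dp+\frac1r>1$ on $\R^d$, with divergence-free drifts that are not required to solve a fluid equation. One might expect such examples in the whole supercritical range $\frac dp+\frac2r>1$. Our main result shows that this is false, and gives the exact range. Set
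\[
\mathcal U:=\Big\{(p,r)\in[1,\infty]^2:\ p>d,\quad r\ge2,\quad \frac dp+\frac1r\le1\Big\}.
\]

\begin{theorem}\label{main}
Let $d\ge2$, $\kappa\in(0,1]$ and $p,r\in[1,\infty]$.
\begin{enumerate}
\item Let $(p,r)\in\mathcal U$ and let $v\in L^r_tL^p$ be divergence-free. For a.e.\ $x\in\T$ there is a trajectory of $v$ starting at $x$, and all such trajectories have the same law. Equation \eqref{fpe} has at most one solution for each absolutely continuous initial law.
\item Let $(p,r)\notin\mathcal U$. There is a weak solution $v\in L^r_tL^p$ of the Euler equations such that from every $x\in\T$ there start two trajectories with different laws, both satisfying $\bE\int_0^T|v(t,X_t)|\dif t<\infty$.
\item If $\min(p,r)<2$, then (2) also holds for the Navier--Stokes equations with any $\nu\in(0,1]$.
\end{enumerate}
\end{theorem}

Part (1) covers the supercritical spaces $L^{d+1}_{t,x}$ and $L^2_tL^{2d}$, and assumes no Krylov estimate or density bound on the competing trajectories. It also covers the critical line $\frac dp+\frac2r=1$ except for its endpoint $(d,\infty)$, where (2) applies. In particular the critical case in dimension two, which is marked as open in \cite[Figure 1]{LRZ25}, is decided for almost every starting point.

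Parts (2) and (3) come from two constructions. Let $\mathcal A$ be the set of triples $(p,r,s)$, $s>1$, such that for some $\theta\in(0,1)$
\begin{equation}\label{setA}
\Big(\frac1p-\frac12\Big)+\theta\Big(\frac1r-\frac12\Big)>0,\qquad \frac1s-\frac1d>\frac{1-\theta}2 .
\end{equation}
Solving for $\theta$ shows that $\mathcal A$ contains all triples allowed in \cite[Theorem 1.7]{LRZ25}. Every pair in \eqref{old} occurs, with $s$ close to $1$.

\begin{theorem}\label{steer}
Let $d\ge2$. There exist
\begin{enumerate}
\item a weak solution $v\in L^\infty_tL^d$ of the Euler equations which lies in $C_tL^p$ for all $p<d$ and in $L^r_tL^p$ whenever $\frac dp+\frac1r>1$, and
\item for each $\nu\in[0,1]$ and $(p,r,s)\in\mathcal A$, a weak solution $v\in L^r_tL^p\cap L^1_tW^{1,s}\cap C_tL^1$ of \eqref{ns}, which lies in $C_tL^p$ if $r=\infty$,
\end{enumerate}
with the following property. For every $\kappa\in[0,1]$ and any two probability measures $\mu_0,\mu_T$ on $\T$, equation \eqref{fpe} has a solution with these initial and terminal values. In particular, for all $x,y\in\T$ there is a trajectory with $X_0=x$, $X_T=y$ and $\bE\int_0^T|v(t,X_t)|\dif t<\infty$.
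\end{theorem}

\begin{theorem}\label{collapse}
Let $d\ge2$, $\nu\in[0,1]$, $1\le r<2$ and $1\le s<d$. There are a weak solution $v\in L^r_tC(\T)\cap L^1_tW^{1,s}$ of \eqref{ns}, a time $T_0\in(0,T]$ and a finite set $Z\subset\T$ with the following property. For every $\kappa\in(0,1]$ and $x\in\T$, one trajectory from $x$ satisfies $\bP(X_{T_0}\in Z)\ge\frac12$, and another has a bounded density at time $T_0$. For $\kappa=0$, at least two trajectories start from almost every $x$.
\end{theorem}

If $(p,r)\notin\mathcal U$, then $p\le d$, or $\frac dp+\frac1r>1$, or $r<2$. Hence Theorems \ref{steer} and \ref{collapse} imply parts (2) and (3) of Theorem \ref{main}.

The classification is complete for the Euler equations and for general divergence-free drifts. It is not complete for the Navier--Stokes equations: we leave open the pairs outside $\mathcal U$ with $p,r\ge2$, other than $(2,2)$. Our method would need nontrivial solutions of \eqref{ns} with compact time support in those spaces.

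\begin{remark}
In the supercritical range, ``almost every'' cannot be dropped from Theorem \ref{main}(1). The following is a divergence-free variant of an example in \cite{GG25}. If $\frac dp+\frac2r>1$, choose $\alpha\in(0,\frac12)$ with $\alpha(1+\frac dp)>1-\frac1r$. With $\psi_e$ as in \eqref{psi} and $|e|=1$, let
\[
v=\sum_\pm\pm\alpha t^{\alpha-1}\psi_e\big(5t^{-\alpha}(x\mp t^\alpha e)\big)
\]
for small $t$, cut off smoothly at later times. Then $v\in L^r_tL^p$. Both processes $\pm t^\alpha e+\sqrt{2\kappa}W_t$ solve \eqref{sde} up to a positive stopping time, and they can be continued because $v$ is smooth for $t>0$.
\end{remark}

\subsection{Previous results on uniqueness}
For divergence-free $v\in L^\infty_tL^d$, uniqueness in law holds among solutions obeying a Krylov estimate \cite{RZ23,RZZ25}. Theorem \ref{steer} shows that some such restriction is necessary. In the same class, Luo and Zhao \cite{LZ26} found a drift for which the law is unique but there is no strong solution.

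For supercritical divergence-free drifts, uniqueness is known for limits of smooth approximations and in energy classes \cite{ZZ21,HZ23,GP24}. Galeati \cite{Gal24} proved almost everywhere uniqueness for three-dimensional Leray solutions, using their Sobolev regularity. The condition $\frac dp+\frac1r\le1$ appears in Krylov's existence theorem \cite{Kry20}, where weak uniqueness is posed as an open problem. Theorem \ref{main}(1) can be seen as a stochastic counterpart of the almost everywhere uniqueness theorems for ODEs in \cite{CC21,BCDL21}.

\subsection{Previous results on non-uniqueness}
The closest works are \cite{LRZ25,LR25}. Like \cite{BCDL21}, they build positive solutions of the forward equation by convex integration and then apply the superposition principle. For $d=2$ and $r<2$, Moerschell and Sorella \cite{MS24} found a divergence-free drift in $L^r_tL^\infty$ with several bounded solutions of \eqref{fpe}. Such a drift cannot lie in $L^2_{t,x}$, so it is not a weak solution of \eqref{ns}. Cheskidov and Liu \cite{CLi26} obtained non-uniqueness for the advection--diffusion equation logarithmically close to $L^2_tL^\infty$. For the Navier--Stokes equations themselves, non-uniqueness of weak solutions goes back to Buckmaster and Vicol \cite{BV19}. Cheskidov and Luo \cite{CL22,CL23} reached $L^{2-}_tL^\infty$ and, for $d=2$, $C_tL^{2-}$.

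\subsection{Ideas of the proof}
For uniqueness it is enough to show that a uniformly distributed particle stays uniformly distributed, since Girsanov's theorem then applies. We work on time steps of length $\ell^2$ and switch off the drift once its integral along the path reaches $\ell$. The main estimate, Proposition \ref{key}, bounds the excess density in $L^{r'}_tL^{p'}$ by the $L^1$ norm of the flux that creates it. It is related to the Aleksandrov-type estimates of \cite{Kry20}. However, it has no additive constant, and it keeps the usual order of the two norms when $p<r$. Its proof uses the functional $\int_0^{\ell^2}\|(e^{s\Delta}\rho-1)_+\|_{L^{p'}}^{r'}\dif s$ and the positivity of $\rho$.

For non-uniqueness we use convex integration only for the fluid equation. The particle is moved by small, almost rigid translations, and its Brownian deviations are undone by faster translations at finer scales. In Theorem \ref{steer} only one translation is active at any time, which gives the bound in $L^\infty_tL^d$. In Theorem \ref{collapse} many act at once, which gives the bound in $L^r_tL^\infty$. Translating nested cubes is an idea of Kumar \cite{Kum24}, and doing so asynchronously and recursively is an idea of Bru\`e, Colombo and Kumar \cite{BCK24}. Both papers treat the case without noise. We turn the translations into fluid flows with the subsolution theorem of De Lellis and Sz\'ekelyhidi \cite{DLS10} and a variant of the schemes in \cite{BCV22,CL22,CL23,LRZ25}.

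\subsection{Organization of the paper}
Section \ref{s:uniq} derives Theorem \ref{main}(1) from Proposition \ref{key}, which is proved in Section \ref{s:key}. Sections \ref{s:steer} and \ref{s:collapse} prove Theorems \ref{steer} and \ref{collapse}. Both use Proposition \ref{ci}, which is proved in Section \ref{s:ci}.

\medskip
\noindent\textbf{Notations.} We identify absolutely continuous measures with their densities. The total variation norm is $\|\cdot\|$, the Kantorovich distance is $\mathcal W_1$, and $B_R=B(0,R)$. We write $G_s(x)=(4\pi s)^{-d/2}e^{-|x|^2/4s}$, and extend objects on $\T$ periodically when convolving with it. Two standard facts are used throughout.
\begin{itemize}
\item[(S)] \emph{Superposition principle.} Every solution of \eqref{fpe} is the family of time marginals of a trajectory. This is \cite[Theorem 2.5]{Tre16}, applied after embedding $\T$ smoothly in $\R^{2d}$.
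\item[(B)] If $v\in L^1_{t,x}$ is divergence-free and $\lambda$ is a bounded probability density, then \eqref{fpe} has a solution starting from $\lambda$ with $\mu_t\le\|\lambda\|_{L^\infty}$. To see this, mollify $v$, use the maximum principle and take a weak-$*$ limit.
\end{itemize}

\section{Uniqueness in the range $\mathcal U$}\label{s:uniq}

By rescaling time we may take $\kappa=1$. By lowering $p$ to $\min(p,2d)$ and then lowering $r$, we may assume
\[
d<p\le2d,\qquad \frac dp+\frac1r=1 .
\]
Then $2\le r<\infty$ and $v\in L^2_{t,x}$. In this section and the next, the conjugate exponents are
\[
a:=r'=p/d\in(1,2],\qquad q:=p'\in(1,2),
\]
and implicit constants depend only on $d$ and $p$.

\begin{proposition}\label{key}
Let $0<\ell\le\frac14$. Let $(\rho_t)_{0\le t\le\ell^2}$ be a weakly continuous curve of probability measures such that $\rho_0=1$ and
\begin{equation}\label{mass}
\rho_t(B(y,\ell))\le(4\ell)^d\qquad\text{for all }t,y.
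\end{equation}
Suppose that $\partial_t\rho-\Delta\rho=-\dv F$, where the $F_t$ are vector measures with $D:=\ell^{-1}\int_0^{\ell^2}\|F_t\|\dif t<\infty$. Then $\rho_t$ is absolutely continuous for a.e.\ $t$, and
\[
\|\rho-1\|_{L^1_tL^1}\les\ell^2D,\qquad \|(\rho-1)_+\|_{L^a_tL^q}\les\ell D^{1/a}.
\]
\end{proposition}

For $\Lambda\ge1$ and a time interval $I$, put
\[
v^\Lambda=v\mathbf 1_{\{|v|>\Lambda\}},\qquad e(I)=\|v^\Lambda\|_{L^2(I\times\T)}^2+\|v^\Lambda\|^r_{L^r(I;L^p)}.
\]
The set function $e$ is additive, and $e([0,T])\to0$ as $\Lambda\to\infty$.

\begin{lemma}\label{step}
There is $c=c(d,p)>0$ such that the following holds if $\Lambda\ell\le c$. Let $X$ be a trajectory on $I=[t_0,t_0+\ell^2]$ with marginals $\mu_t$, and suppose $\mu_{t_0}=1$. Then
\[
\int_I\|\mu_t-1\|\dif t\les\ell^2e(I).
\]
\end{lemma}

\begin{proof}
Take $t_0=0$ and write $e=e(I)$. Define
\[
\zeta=\inf\Big\{t:\int_0^t|v(s,X_s)|\dif s\ge\ell\Big\},\qquad Y_t=X_0+\int_0^{t\wedge\zeta}v(s,X_s)\dif s+\sqrt2W_t .
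\]
Let $P=\bP(\zeta\le\ell^2)$, let $\rho_t$ be the law of $Y_t$, and let $\varrho_t=\bP(X_t\in\cdot\,,\,t<\zeta)$. Both $\rho_t-\varrho_t$ and $\mu_t-\varrho_t$ are nonnegative measures of mass at most $P$.

The point $Y_t$ lies within distance $\ell$ of the uniformly distributed point $X_0+\sqrt2W_t$, so \eqref{mass} holds. By It\^o's formula and $\dv v=0$,
\[
\partial_t\rho-\Delta\rho=-\dv F,\qquad F=v(\varrho-1).
\]
The corresponding $D$ is finite because $\iint|v|\dif\varrho_t\dif t\le\ell$. Proposition \ref{key} shows that $\varrho_t\le\rho_t$ has a density for a.e.\ $t$, and that
\begin{equation}\label{L1}
\int_I\big(\|\varrho_t-1\|+\|\mu_t-1\|\big)\dif t\les\ell^2(D+P).
\end{equation}

We first bound $P$. Split $\int_0^{\zeta\wedge\ell^2}|v^\Lambda(t,X_t)|\dif t=A_1+A_2$ according to whether $\varrho_t(X_t)\le2$ or $\varrho_t(X_t)>2$. Cauchy--Schwarz in time gives $\bE A_1^2\le2\ell^2e$. Since $\varrho\le2(\varrho-1)$ where $\varrho>2$, we have $\bE A_2\le2\ell D$. If $\Lambda\ell\le\frac12$, then $A_1+A_2\ge\ell/2$ on $\{\zeta\le\ell^2\}$. Markov's inequality therefore gives
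\begin{equation}\label{P}
P\les e+D.
\end{equation}

To bound $D$, use
\[
|F|\le\Lambda|\varrho-1|+|v^\Lambda|(1-\varrho)_++|v^\Lambda|(\rho-1)_+,\qquad (1-\varrho)_+^2\le|\varrho-1|.
\]
By H\"older's inequality, \eqref{L1} and Proposition \ref{key},
\[
D\les\Lambda\ell(D+P)+e^{1/2}(D+P)^{1/2}+e^{1/r}D^{1/a}.
\]
Insert \eqref{P} and apply Young's inequality, recalling that $\frac1r+\frac1a=1$. For small $\Lambda\ell$ we get $D+P\les e$, and \eqref{L1} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Applying (S) to the constant solution gives a trajectory, with law $\overline{\mathbf Q}$, all of whose marginals equal $1$. Disintegrating $\overline{\mathbf Q}$ over the initial point gives existence for a.e.\ $x$.

\emph{Step 1: the uniform law is preserved.} Let $\mathbf Q$ be the law of any trajectory with marginals $\mu_t$ and $\mu_0=1$. Put $E(t)=\|\mu_t-1\|$. Fix $t_0$, and write the minimum of the measures $\mu_{t_0}$ and $\mathrm dx$ as $f\mu_{t_0}=\bar f\dif x$, with $0\le f,\bar f\le1$. The probability measure
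\[
f(X_{t_0})\,\mathbf Q+(1-\bar f(X_{t_0}))\,\overline{\mathbf Q}
\]
defines a trajectory on $[t_0,T]$. Its marginals satisfy $\tilde\mu_{t_0}=1$ and $\|\tilde\mu_t-\mu_t\|\le E(t_0)$. By Lemma \ref{step}, there is $t_1\in[t_0+\ell^2/2,t_0+\ell^2]$ with
\[
E(t_1)\le E(t_0)+Ce([t_0,t_0+\ell^2]).
\]
Start from $t_0=0$ and repeat as long as $t_k+\ell^2\le T$. Each time lies in at most three of the intervals $[t_k,t_k+\ell^2]$. Hence $E\le3Ce([0,T])$ on an $\ell^2$-dense subset of $[0,T]$. Since $E$ is lower semicontinuous, letting $\ell\to0$ and then $\Lambda\to\infty$ gives $E\equiv0$. In particular
\begin{equation}\label{energy}
\bE^{\mathbf Q}\int_0^T|v(t,X_t)|^2\dif t=\|v\|^2_{L^2_{t,x}}<\infty .
\end{equation}

\emph{Step 2: individual starting points.} Consider the pairs $(x,\mathbf Q^x)$ in which $\mathbf Q^x$ is the law of a trajectory from $x$ and
\[
\mathbf Q^x\Big(\int_0^T|v(t,X_t)|^2\dif t=\infty\Big)>0 .
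\]
They form a Borel set, since the martingale problem amounts to countably many identities for stopped processes. Its projection $N\subset\T$ is analytic. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95} provides a Lebesgue measurable selection $N\ni x\mapsto\mathbf Q^x$. Off $N$, let $\mathbf Q^x$ be the disintegration of $\overline{\mathbf Q}$. Step 1 applies to $\int\mathbf Q^x\dif x$, and \eqref{energy} forces $|N|=0$.

For $x\notin N$, every trajectory from $x$ satisfies $\int_0^T|v(t,X_t)|^2\dif t<\infty$ almost surely. By Girsanov's theorem, any two weak solutions with this property and the same starting point have the same law \cite[Proposition 5.3.10]{KS91}. The assertion on \eqref{fpe} follows from (S) and disintegration.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s:key}

The functional $N(u)=\|(u-1)_+\|_{L^q}^a$ is continuously differentiable on $L^q(\T)$, with
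\[
N'(u)=a\|(u-1)_+\|_{L^q}^{a-q}(u-1)_+^{q-1},
\]
read as zero if $u\le1$. We will use the identities
\[
d(a-1)=p-d,\qquad da/q=p-1,\qquad q/p=q-1.
\]
The second shows that $a\le q$ exactly when $p\le d+1$.

\subsection{A bound summable over scales}

\begin{lemma}\label{lip}
Let $d<p\le d+1$, let $\rho$ be a probability measure satisfying \eqref{mass}, and put $u_s=G_s*\rho$. Then
\[
\sup_y\int_0^{\ell^2}|\nabla G_s*N'(u_s)(y)|\dif s\les\ell^{p-d}.
\]
\end{lemma}

\begin{proof}
We may take $y=0$. Write $R=\sqrt s$ and
\[
K(R)=R^2|\nabla G_s*N'(u_s)(0)|,\qquad m(R)=\int_{\R^d}e^{-|x|/R}\rho(\mathrm dx).
\]
The function $m$ is increasing, and $m(2\ell)\les\ell^d$ by \eqref{mass}. We claim that for $R\le\ell$
\begin{equation}\label{claim}
K(R)\les R^{p-d}+m(2R)^{a-1}-m(R)^{a-1}.
\end{equation}
After integration against $\mathrm dR/R$ the last two terms telescope. They contribute at most $m(2\ell)^{a-1}\log2\les\ell^{p-d}$, so \eqref{claim} implies the lemma.

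Fix $R$ and abbreviate $u=u_s$, $f=(u-1)_+$, $n=\|f\|_{L^q}$ and $m=m(R)$. We may assume $n>0$. Let $J=\int_{\R^d}|\nabla G_s|f^{q-1}$. H\"older's inequality on $\T$ gives
\[
J\les R^{-1-d/p}n^{q-1}.
\]
Jensen's inequality and the bound $R|\nabla G_s|*G_s\les R^{-d}e^{-|x|/R}$ give
\[
J\les R^{-1}(R^{-d}m)^{q-1}.
\]
Take the geometric mean of these bounds with weights $\frac{q-a}{q-1}$ and $\frac{a-1}{q-1}$. This yields $J\les R^{-2}n^{q-a}m^{a-1}$, hence $K(R)\les m^{a-1}$. So \eqref{claim} holds if $m(2R)\ge2m$, and also if $m\le AR^d$, where $A=A(d)$ is a large constant.

Assume now that $m(2R)<2m$ and $m>AR^d$. The region $|x|\ge4R$ contributes at most $e^{-2}m(2R)\le m/2$ to $m$. Therefore $\rho(B_{4R})\ge m/2$. It follows that $u\gtrsim mR^{-d}$ on $B_R$, and that $f\ge u/2$ there if $A$ is large. Consequently
\begin{equation}\label{lower}
n\gtrsim mR^{-d/p}\ge R^{d/q}.
\end{equation}
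The same lower bound on $\rho(B_{4R})$ gives, for all $z\in\R^d$,
\[
u(z)+u(-z)=2G_s(z)\int e^{-|x|^2/4s}\cosh\Big(\frac{x\cdot z}{2s}\Big)\rho(\mathrm dx)\gtrsim mG_s(z).
\]
Since $1<q<2$, we deduce
\[
|u^{q-1}(z)-u^{q-1}(-z)|\les(mG_s(z))^{q-2}\int|G_s(z-x)-G_s(z+x)|\rho(\mathrm dx).
\]
The kernel $\nabla G_s$ is odd, and $|f^{q-1}-u^{q-1}|\le1$. After rescaling we obtain
\[
|\nabla G_s*f^{q-1}(0)|\les R^{-1}+R^{-1-d(q-1)}m^{q-2}\int k(x/R)\rho(\mathrm dx),
\]
where
\[
k(x)=\int_{\R^d}|z|\,G_1(z)^{q-1}|G_1(z-x)-G_1(z+x)|\dif z.
\]
The function $k$ is $O(|x|)$ at the origin and has Gaussian decay. Thus $k(x)\les e^{-|x|/2}-e^{-|x|}$, and $\int k(x/R)\rho(\mathrm dx)\les m(2R)-m$. Multiply by $R^2n^{a-q}$ and use \eqref{lower} together with $a\le q$:
\begin{align*}
K(R)&\les R^{1+d(a-q)/q}+R^{1-d(q-1)-d(a-q)/p}m^{a-2}(m(2R)-m)\\
&=R^{p-d}+m^{a-2}(m(2R)-m).
\end{align*}
As $m\le m(2R)\le2m$ and $a>1$, this proves \eqref{claim}.
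\end{proof}

\subsection{Conclusion of the proof}
Duhamel's formula reads
\begin{equation}\label{duh}
\rho_t-1=-\int_0^t\nabla G_{t-t'}*F_{t'}\dif t' .
\end{equation}
Since $\|\nabla G_t\|_{L^1}\les t^{-1/2}$, it gives absolute continuity for a.e.\ $t$ and the $L^1_tL^1$ bound.

Suppose first that $p\le d+1$. Put $u(t,s)=G_s*\rho_t$ and
\[
\Phi_\eps(t)=\int_\eps^{\ell^2}N(u(t,s))\dif s .
\]
We have $\partial_tu=\partial_su-\dv(G_s*F_t)$. So $\Phi_\eps$ is absolutely continuous, and
\[
\Phi_\eps'(t)=N(u(t,\ell^2))-N(u(t,\eps))+\int_{\T}\Big(\int_\eps^{\ell^2}\nabla G_s*N'(u(t,s))\dif s\Big)\cdot\mathrm dF_t .
\]
Now $\Phi_\eps(0)=0$ and $\Phi_\eps\ge0$. By Lemma \ref{lip},
\begin{equation}\label{lyap}
\int_0^{\ell^2}N(u(t,\eps))\dif t\le\int_0^{\ell^2}N(u(t,\ell^2))\dif t+C\ell^{p-d+1}D.
\end{equation}

Let $z=\ell^{-d}D$. Convolving \eqref{duh} with $G_{\ell^2}$ gives
\[
\|u(t,\ell^2)-1\|_{L^q}\les\ell^{d/q}z,\qquad \|u(t,\ell^2)-1\|_{L^1}\les\ell^dz.
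\]
Also $u(t,\ell^2)\les1$ by \eqref{mass}. Since $a/q\le1\le a$,
\[
N(u(t,\ell^2))\les\ell^{p-1}\min(z^a,z^{a/q})\le\ell^{p-1-d}D.
\]
Letting $\eps\to0$ in \eqref{lyap}, Fatou's lemma gives
\begin{equation}\label{final}
\int_0^{\ell^2}\|(\rho_t-1)_+\|_{L^q}^a\dif t\les\ell^{p-d+1}D\le\ell^aD.
\end{equation}

If $d+1<p\le2d$, put $q_0=1+\frac1d$. Interpolation with $\|(\rho_t-1)_+\|_{L^1}\le1$ gives $\|(\rho_t-1)_+\|_{L^q}^a\le\|(\rho_t-1)_+\|_{L^{q_0}}^{q_0}$. By the first inequality in \eqref{final} for the exponent $d+1$, the time integral of the right side is $\les\ell^2D\le\ell^aD$. \qed

\section{Construction of non-unique solutions in the $L^\infty_tL^d$ scale}\label{s:steer}

\subsection{Two tools}
Fix $h\in C_c^\infty(B_4)$ with $h=|x|^2/(2d-2)$ on $B_3$. For $e\in\R^d$ set
\begin{equation}\label{psi}
\psi_e=e\Delta h-\nabla(e\cdot\nabla h),\qquad S_e=(e\cdot x)(\Delta h\,\Id-\nabla^2h).
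\end{equation}
Both are linear in $e$, and $S_e$ is symmetric. Direct computation gives $\dv\psi_e=0$ and $\dv S_e=\psi_e$. On $B_3$ we have $\psi_e=e$ and $S_e=(e\cdot x)\Id$.

Given $\theta>0$, we call the spaces $L^r_tL^p$ and $L^1_tW^{1,s}$ ($s>1$) \emph{admissible} if, respectively,
\[
\Big(\frac1p-\frac12\Big)+\theta\Big(\frac1r-\frac12\Big)>0,\qquad \frac1s-\frac1d>\frac{(1-\theta)_+}2 .
\]
The space $L^1_tL^1$ is always admissible, and so is $L^1_tW^{1,s}$ for $s$ near $1$. If $\theta<1$, so is $L^\infty_tL^1$.

\begin{proposition}\label{ci}
Let $\theta>0$ and $\nu\in[0,1]$, and let $\mathbb X$ be a finite intersection of admissible spaces. Let $I$ be a bounded open interval, and let $u,R\in C_c^\infty(I\times\T)$, with $R$ symmetric, satisfy
\begin{equation}\label{nsr}
\partial_tu+\dv(u\otimes u)-\nu\Delta u+\nabla\pi=\dv R,\qquad \dv u=0.
\end{equation}
For every $\delta>0$ there is a weak solution $u+w$ of \eqref{ns} on $\R\times\T$ with
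\[
\|w\|_{\mathbb X}\le\delta,\qquad \|w\|_{L^2_{t,x}}^2\le C_d\|R\|_{L^1_{t,x}}+\delta .
\]
Moreover, $w$ is a limit in $\mathbb X\cap L^2_{t,x}$ of divergence-free fields in $C_c^\infty(I\times\T)$.
\end{proposition}

\subsection{Building blocks}
We prove the two cases of Theorem \ref{steer} together. In case (1) let $\nu=0$ and $\mathcal E=[1,\infty]^2$. In case (2) let $\mathcal E=\{(p,r),(1,1),(2,2),(1,\infty)\}$. Write $\lambda_{z,\ell}$ for the uniform probability measure on $B(z,\ell)$.

\begin{lemma}\label{pulse}
There are $c\in(0,\frac12)$ and $C$ such that the following holds for all small $\ell$. Let $z\in\T$, $|e|=1$ and $I=[t_0,t_1]$ with $|I|=c^3\ell^2$. There is a weak solution $v\in C(\R;L^1)$ of \eqref{ns}, vanishing for $t\notin I$, such that:
\begin{enumerate}
\item[(i)] $\|v\|_{L^{\bar r}_tL^{\bar p}}\le C\ell^{d/\bar p+2/\bar r-1}$ for $(\bar p,\bar r)\in\mathcal E$, and in case (2) also $\|v\|_{L^1_tW^{1,s}}\le C\ell^{d/s}$;
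\item[(ii)] for every $\kappa\in[0,1]$, any solution given by (B) with $\mu_{t_0}=\lambda_{z,\ell}$ satisfies
\[
\mathcal W_1(\mu_{t_1},\lambda_{z+c\ell e,\ell})\le c\ell/2 .
\]
\end{enumerate}
\end{lemma}

We call $v$ a \emph{pulse} of radius $\ell$, centre $z$ and direction $e$.

\begin{proof}
Fix $0\le g_0\in C_c^\infty(0,1)$ with integral $1$. Put $g=cg_0$ and $\bar u=g(t)\psi_e(x)$. For a field $U$ let
\[
U^\ell(t,x)=\frac1{c^3\ell}\,U\Big(\frac{t-t_0}{c^3\ell^2},\frac{x-z}\ell\Big).
\]
We will construct $v=U^\ell$ with a decomposition $U=U_1+U_2$ such that
\begin{equation}\label{split}
U_1=ge\ \text{ on }B_2,\qquad U_1=0\ \text{ off }B_4,\qquad \|U_2\|_{L^1_{t,x}}\le C_dc^{3/2}.
\end{equation}

\emph{Case (1).} We use the following form of \cite[Proposition 3.3 in the arXiv version]{DLS10}. Let $\bar u,\Sigma\in C_c^\infty((0,1)\times B_4)$ satisfy $\dv\bar u=0$ and $\partial_t\bar u+\dv\Sigma=0$, where $\Sigma$ is symmetric with traceless part $\mathring\Sigma$. Let $\bar e\in C([0,1]\times\overline{B_4})$ exceed $\frac d2\lambda_{\max}(\bar u\otimes\bar u-\mathring\Sigma)$ on $(0,1)\times B_4$. Then there is a weak Euler solution $U\in C([0,1];L^2_{\rm weak}(\R^d))$, with pressure $(\tr\Sigma-|U|^2)/d$, such that $U(0)=U(1)=0$ and $|U(t)|^2=2\bar e(t)\mathbf 1_{B_4}$ for every $t\in(0,1)$.

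Choose $k\in C_c^\infty(B_4)$ equal to $(e\cdot x)^2/2$ on $B_3$, and take
\[
\Sigma=-g'S_e+g^2(\nabla^2k-\Delta k\,\Id),\qquad \bar e=\tfrac d2\lambda_{\max}(\bar u\otimes\bar u-\mathring\Sigma)+c^3t(1-t).
\]
The resulting $U$ is bounded. Its $L^2$ norm is continuous in time, so its extension by zero lies in $C(\R;L^2)$. Now (i) follows by scaling.

On $B_3$ we have $\mathring\Sigma=g^2(e\otimes e-\Id/d)$, and hence $|U|^2=g^2+O(c^3)$. The tensor in
\[
\partial_t(U-\bar u)=-\dv\big(U\otimes U-|U|^2\Id/d-\mathring\Sigma\big)
\]
is therefore $O(c^2)$ on $B_3$. Fix $0\le\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$. Testing with $\chi e$ gives $\int\chi(U-ge)\cdot e=O(c^2)$ at all times. Thus
\[
\int\chi|U-ge|^2=\int\chi(|U|^2-g^2)-2g\int\chi(U-ge)\cdot e=O(c^3),
\]
and \eqref{split} holds with $U_2=(U-ge)\mathbf 1_{B_2}$.

\emph{Case (2).} The field $u=\bar u^\ell$ solves \eqref{nsr} with a stress made of the rescaled tensor $g'S_e$ and of $u\otimes u-\nu(\nabla u+\nabla u^T)$. For fixed $c$ this stress is $O(\ell^{-2})$ on a set of measure $O(\ell^{d+2})$, and zero elsewhere. Apply Proposition \ref{ci} with $\theta$ from \eqref{setA}, $\delta=\ell^{d+2}$ and
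\[
\mathbb X=L^r_tL^p\cap L^1_tL^1\cap L^\infty_tL^1\cap L^1_tW^{1,s}.
\]
Then $v=u+w$ satisfies (i). With $U_1=\bar u$ we have $\|U_2\|_{L^1_{t,x}}=\ell^{-d-1}\|w\|_{L^1_{t,x}}\le\ell$, which gives \eqref{split} for small $\ell$.

\emph{Proof of (ii).} Represent $\mu$ by (S) and pass to the rescaled variables. Then $X_0$ is uniform in $B_1$, all marginals are bounded by $|B_1|^{-1}$, and
\[
X_t=X_0+\int_0^tU_1(s,X_s)\dif s+Y_t,\qquad Y_t=\int_0^tU_2(s,X_s)\dif s+\sqrt{2\kappa c^3}\,W_t .
\]
By \eqref{split}, $Y^*=\sup_{t\le1}|Y_t|$ satisfies $\bE Y^*\le C_dc^{3/2}$. If $Y^*<\frac12$, the path stays in $B_2$ and $X_1=X_0+ce+Y_1$. In any case $|X_1|\le4+2Y^*$, because outside $B_4$ the increments of $X$ are those of $Y$. Therefore
\[
\bE|X_1-X_0-ce|\le C_d\bE Y^*\le C'_dc^{3/2}.
\]
We fix $c$ so small that the right side is at most $c/2$.
\end{proof}

\subsection{The iteration}
We construct $v$ and $\mu$ outside a shrinking finite union of closed intervals, which we call \emph{gaps}. If measures $\mu_a,\mu_b$ are assigned to the endpoints of a gap $J=[a,b]$, its \emph{defect} is
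\[
\mathfrak d(J)=\mathcal W_1(\mu_a,\mu_b)+\sqrt{2d|J|}.
\]

\begin{proposition}\label{iter}
Let $J=[a,b]$ and $\delta>0$. For all small $\ell$ there are finitely many disjoint gaps $J'\subset J$ and a field $v_J$ with the following properties. The field $v_J$ is a sum of at most $C_\delta/\ell$ pulses of radius $\ell$, whose time intervals lie in $J$ and overlap neither each other nor the gaps. For every $\kappa\in[0,1]$ and all probability measures $\mu_a,\mu_b$, one can define $\mu_t$ on $J$ outside the interiors of the gaps so that it solves \eqref{fpe} there with drift $v_J$, and
\[
\sum_{J'}\mathfrak d(J')\le\tfrac12\mathfrak d(J)+\delta,\qquad \iint|v_J|\dif\mu_t\dif t\le C\mathfrak d(J)+\delta .
\]
The constant $C$ does not depend on $J$, $\delta$ or $\ell$.
\end{proposition}

\begin{proof}
Let $\eta$ be a small multiple of $\delta$. Choose an $\eta$-net $z_1,\dots,z_N$ of $\T$ and smooth probability densities $\lambda_i$ supported in $B(z_i,\eta)$. For each ordered pair $(i,j)$, let $d_{ij}$ and $e_{ij}$ be the length and direction of a shortest segment from $z_i$ to $z_j$. The \emph{$(i,j)$-chain} consists of $n_{ij}=\lfloor d_{ij}/(c\ell)\rfloor$ successive pulses with direction $e_{ij}$ and centres $z_i+kc\ell e_{ij}$, $0\le k<n_{ij}$.

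There are $O_\eta(1/\ell)$ pulses in all, of total duration $O_\eta(\ell)$. Arrange the chains one after another, with a gap before each pulse and a last gap ending at $b$. Make the gaps so short that $\sum\sqrt{2d|J'|}\le\eta$ and that gaps and pulses together fill an interval $[a',b]$ with $a'>a$. This defines $v_J$, independently of $\kappa$, $\mu_a$ and $\mu_b$.

On $[a,a']$ let $\mu_t=e^{\kappa(t-a)\Delta}\mu_a$. Then $\mathcal W_1(\mu_{a'},\mu_b)\le\mathfrak d(J)$. Projecting an optimal coupling onto the net gives weights $\pi_{ij}\ge0$ of sum $1$ with
\begin{equation}\label{coupling}
\sum\pi_{ij}d_{ij}\le\mathfrak d(J)+2\eta,\qquad \mathcal W_1\Big(\mu_{a'},\sum\pi_{ij}\lambda_i\Big)+\mathcal W_1\Big(\mu_b,\sum\pi_{ij}\lambda_j\Big)\le4\eta .
\end{equation}

Fix $(i,j)$, and put $\mu^{ij}_{a'}=\lambda_i$ and $\mu^{ij}_b=\lambda_j$. On the time interval of each pulse, let $\mu^{ij}$ be a solution given by (B), started afresh from
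\begin{itemize}
\item $\lambda_i$, if the pulse precedes the $(i,j)$-chain;
\item $\lambda_{z,\ell}$, if it belongs to that chain and has centre $z$;
\item $\lambda_j$, if it follows that chain.
\end{itemize}
We estimate the sum of the $\mathcal W_1$-jumps of $\mu^{ij}$ across the gaps, and the flux $\iint|v_J|\dif\mu^{ij}_t\dif t$.

By Lemma \ref{pulse}, each pulse of the $(i,j)$-chain contributes at most $c\ell/2$ to the jumps and $C\ell^{-d}\ell^{d+1}=C\ell$ to the flux. Any other pulse, on an interval $I$, contributes $O_\eta(\ell^{d+1})$ to the flux. By Duhamel's formula it moves its initial density $\lambda\in\{\lambda_i,\lambda_j\}$ a $\mathcal W_1$-distance of at most
\[
\|\lambda\|_{L^\infty}\|v_J\|_{L^1(I\times\T)}+|I|\,\|\nabla\lambda\|_{L^1}=O_\eta(\ell^2).
\]
Passing from $\lambda_i$ to $\lambda_{z_i,\ell}$, and from $\lambda_{z_i+n_{ij}c\ell e_{ij},\ell}$ to $\lambda_j$, costs at most $2\eta+3\ell$. So the jumps add up to at most $\frac12d_{ij}+2\eta+O_\eta(\ell)$, and the flux is at most $Cd_{ij}+O_\eta(\ell)$.

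Set $\mu_t=\sum\pi_{ij}\mu^{ij}_t$ during the pulses. Convexity of $\mathcal W_1$ and \eqref{coupling} give both estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steer}]
Start with $\mathcal J_0=\{[0,T]\}$. Apply Proposition \ref{iter} to each $J\in\mathcal J_n$ with $\delta=2^{-n}/\#\mathcal J_n$ and a common radius $\ell_n$. Let $\mathcal J_{n+1}$ be the family of new gaps, and let $v_n=\sum_{J\in\mathcal J_n}v_J$. The pulses have disjoint time supports, so Lemma \ref{pulse}(i) gives
\[
\|v_n\|_{L^{\bar r}_tL^{\bar p}}\le C_n\ell_n^{d/\bar p+1/\bar r-1}\qquad\text{for }(\bar p,\bar r)\in\mathcal E,
\]
and in case (2) also $\|v_n\|_{L^1_tW^{1,s}}\le C_n\ell_n^{d/s-1}$. Here $C_n$ does not depend on $\ell_n$.

We choose $\ell_n$ so small that $v_n$ has norm at most $2^{-n}$ in $L^2_{t,x}\cap C_tL^1$. In case (1) we require the same in $L^1_tL^{n+1}$. In case (2) we require it in $L^r_tL^p\cap L^1_tW^{1,s}$. This is possible because \eqref{setA} implies $s<d$ and \eqref{old}, hence $\frac dp+\frac1r>1$.

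The sum $v=\sum v_n$ converges in $L^2_{t,x}$. It solves \eqref{ns}, since no two pulses are active at the same time. In case (2) it has the stated regularity. In case (1), Lemma \ref{pulse}(i) bounds all pulses in $L^\infty_tL^d$ by one constant. So $v\in L^\infty_tL^d\cap C_tL^1\cap L^1_tL^P$ for every $P<\infty$, and interpolation gives the remaining spaces.

Now fix $\kappa$, $\mu_0$ and $\mu_T$. Proposition \ref{iter} defines $\mu_t$ outside the interiors of the gaps in $\mathcal J_n$, successively in $n$, without changing earlier values. The numbers $D_n=\sum_{J\in\mathcal J_n}\mathfrak d(J)$ satisfy $D_{n+1}\le\frac12D_n+2^{-n}$, so $\sum D_n<\infty$. Hence the total length of the gaps tends to zero, $\mu_t$ is defined for a.e.\ $t$, and $\iint|v|\dif\mu_t\dif t<\infty$. For smooth $\phi$,
\[
\Big|\int\phi(T)\dif\mu_T-\int\phi(0)\dif\mu_0-\int_{[0,T]\setminus\bigcup\mathcal J_n}\int(\partial_t+\kappa\Delta+v\cdot\nabla)\phi\dif\mu_t\dif t\Big|\le C_\phi D_n ,
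\]
because the expression inside is the sum of the increments of $\int\phi(t)\dif\mu_t$ across the gaps. Let $n\to\infty$. We find that $\mu$ has a weakly continuous representative which solves \eqref{fpe} and takes the prescribed values at $0$ and $T$. The last assertion of the theorem follows from (S).
\end{proof}

\section{Construction of non-unique solutions in the $L^r_tL^\infty$ scale}\label{s:collapse}

We now prove Theorem \ref{collapse}. We may assume $r,s>1$. Fix $\eps\in(0,1)$ so small that
\[
\beta:=2+2\eps-\eps^2/2\qquad\text{satisfies}\qquad \gamma:=\beta-r(\beta-1)>\eps .
\]
Then fix $\alpha<\frac12$ with $\alpha\beta>1$ and $\alpha(\beta+\eps^2)>1+\eps$. Finally let $\ell_0$ be the reciprocal of a large integer, and put $T_0=\ell_0^\beta$. Implicit constants do not depend on $\ell_0$. We take $\ell_0$ so small that $T_0\le T$ and the event
\[
\Omega_0=\big\{\sqrt2|W_t-W_{t'}|\le|t-t'|^\alpha\ \text{ for all }t,t'\in[0,T_0]\big\}
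\]
has probability at least $\frac12$.

\subsection{The tree of time intervals}
A \emph{window} is a triple $(J,\ell,\mathcal Q)$, where $\ell\le\ell_0$, $J$ is a closed interval of length $\ell^\beta$, and $\mathcal Q$ is a finite family of closed cubes of side $\ell$ with disjoint interiors. Let $\varphi$ be their total volume. The purpose of a window is to bring a particle from $\bigcup\mathcal Q$ to the centre of one of the cubes during $J$. The window of generation $0$ is $([0,T_0],\ell_0,\mathcal Q_0)$, where $\mathcal Q_0$ tiles $\T$. Let $Z$ be its set of centres.

Given a window, put $\sigma=\ell^{1+\eps}$ and $m=\lceil\ell^{-\eps^2}\rceil$. Divide $J$ into consecutive intervals
\[
J_0,\ I_1,\ J_1,\ \dots,\ I_m,\ J_m,\qquad |J_0|=(\ell/2)^\beta,\quad |J_k|=(32\sigma)^\beta\ \ (k\ge1),
\]
where the $I_k$ have equal length. For small $\ell_0$ this length lies between $\ell^\beta/(2m)$ and $\ell^\beta/m$. In particular $|I_k|^\alpha\le\sigma/2$.

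Let $\lambda(t)$ decrease smoothly from $1$ to $32\sigma/\ell$ over $J$, dropping by the same amount on each $I_k$. We take $\lambda'$ supported in the interiors of the $I_k$, with $|\lambda'|\les\ell^{-\beta}$ and $|\lambda''|\les m\ell^{-2\beta}$. Divide each cube of $\mathcal Q$, with centre $z$, into $2^d$ subcubes of side $\ell/2$. To the centre $z'$ of a subcube attach the path
\[
y_{z'}(t)=z+\lambda(t)(z'-z).
\]
The window has $m+1$ \emph{children}, which belong to the next generation:
\begin{itemize}
\item on $J_0$, the family of all the subcubes of side $\ell/2$;
\item on $J_k$, $1\le k<m$, the cubes of side $32\sigma$ centred at the points $y_{z'}$, which are at rest during $J_k$;
\item on $J_m$, the cubes of side $32\sigma$ centred at the points $z$.
\end{itemize}
The cubes of each child have disjoint interiors because $\ell/m\gg\sigma$. At the start of each $J_k$, $1\le k\le m$, they cover the balls $B(y_{z'},2\sigma)$.

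The first child has total volume $\varphi$, and each other child has total volume $\les\ell^{\eps d}\varphi$. Let $a\ge0$, $b>0$ and $da+b>\eps$. The sum of the quantity $\varphi^a\ell^b$ over the children is at most $2^{-b}+C\ell^{\eps(da+b-\eps)}$ times its value for the parent. For small $\ell_0$ this factor is uniformly below $1$, so
\begin{equation}\label{tree}
\sum_{\text{all windows}}\varphi^a\ell^b<\infty .
\end{equation}
We need this only for the four pairs
\[
(a,b)=(0,1),\quad(0,\gamma),\quad(1,\eps^2/2),\quad\big(1/s,\ \eps(d/s-1)\big).
\]

\subsection{The velocity field}
On $I_1\cup\dots\cup I_m$ define
\[
u(t,x)=\sum_{z'}\psi_{\dot y_{z'}(t)}\Big(\frac{x-y_{z'}(t)}\sigma\Big).
\]
The paths stay at least $16\sigma$ apart, so the summands have disjoint supports. Thus $u=\dot y_{z'}$ on $B(y_{z'},3\sigma)$.

With $V=\ell^{1-\beta}$ we have $|u|+\sigma|\nabla u|\les V$, and the spatial support of $u$ has measure $\les\varphi\ell^{\eps d}$. By \eqref{psi}, $u$ solves \eqref{nsr} with
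\[
R=\partial_t\sum_{z'}\sigma S_{\dot y_{z'}}\Big(\frac{x-y_{z'}}\sigma\Big)+u\otimes u-\nu(\nabla u+\nabla u^T).
\]
Since $m\sigma\le\ell$ and $V\sigma\ge1$, we have $|R|\les V^2$. Using $d\ge2$, we obtain the following bounds over $I_1\cup\dots\cup I_m$:
\begin{align*}
\|u\|^r_{L^r_tL^\infty}&\les V^r\ell^\beta=\ell^\gamma,\\
\|u\|^2_{L^2_{t,x}}+\|R\|_{L^1_{t,x}}&\les V^2\ell^\beta\varphi\ell^{\eps d}\le\varphi\ell^{\eps^2/2},\\
\|u\|_{L^1_tW^{1,s}}&\les V\sigma^{-1}\ell^\beta(\varphi\ell^{\eps d})^{1/s}=\varphi^{1/s}\ell^{\eps(d/s-1)}.
\end{align*}
By \eqref{tree}, all three are summable over the windows.

The intervals $I_k$ of all windows form a countable family with disjoint interiors. For each such interval $I$, let $u_I$ be the field defined above, extended by zero. Apply Proposition \ref{ci} to $u_I$ with $\mathbb X=L^r_tL^\infty\cap L^1_tW^{1,s}$. Both spaces are admissible for large $\theta$. We choose the errors $\delta_I$ summable, and so small that the correction $w_I$ satisfies $\|w_I\|_{L^1_tL^\infty}\le\sigma/4$. Then
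\[
v=\sum_I(u_I+w_I)\in L^r_tC(\T)\cap L^2_{t,x}\cap L^1_tW^{1,s}
\]
is a weak solution of \eqref{ns}.

\subsection{The two trajectories}
Let $v^n$ be the sum of $u_I+w_I^n$ over the intervals $I$ that belong to windows of generation less than $n$. Here $w^n_I$ is a smooth divergence-free approximation of $w_I$, supported in $I$. We choose it so that $\|w_I^n\|_{L^1_tL^\infty}\le\sigma/2$ and $v^n\to v$ in $L^1_tC(\T)$.

Fix $x\in\T$ and $\kappa\in[0,1]$. Let $X^n$ solve \eqref{sde} from $x$ with drift $v^n$, with the following jumps added. At the right endpoint of each window $(J,\ell,\mathcal Q)$ of generation $n$, the particle jumps to a nearest centre of a cube of $\mathcal Q$, provided that centre is within distance $(\sqrt d+1)\ell$. The process $X^n$ is adapted. By \eqref{tree} with $(a,b)=(0,1)$, the total length of its jumps is bounded by a deterministic sequence tending to zero.

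We claim that the following holds on $\Omega_0$ for every window of generation at most $n$: if $X^n$ lies in $\bigcup\mathcal Q$ at the start of $J$, then it lies at the centre of a cube of $\mathcal Q$ at the end of $J$.

In generation $n$, the drift $v^n$ vanishes on $J$ and the noise moves the particle by at most $\ell^{\alpha\beta}\le\ell$. So the jump takes place, and the claim holds. Now suppose that it holds for the children of a window. At the end of $J_0$ the particle sits at one of the points $y_{z'}$. During $I_1$, the noise and $w_{I_1}^n$ each displace it by at most $\sigma/2$, while $u=\dot y_{z'}$ on $B(y_{z'},3\sigma)$. Hence it stays within $\sigma$ of $y_{z'}$, and the child on $J_1$ returns it to one of the paths. The same happens on $I_2,J_2,\dots$, until the child on $J_m$ brings it to a point $z$. This proves the claim. In particular $\bP(X^n_{T_0}\in Z)\ge\frac12$.

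Subtract the accumulated jumps from $X^n$. Since $v\in L^1_tC(\T)$, the resulting continuous processes satisfy the integral form of \eqref{sde} with drift $v$, up to an error tending uniformly to zero. They are tight jointly with $W$, and the map $X\mapsto\int_0^\cdot v(t,X_t)\dif t$ is continuous on path space. Any limit in law is therefore a trajectory of $v$ from $x$. As $Z$ is closed, it satisfies $\bP(X_{T_0}\in Z)\ge\frac12$.

For $\kappa>0$, take the same limit without the jumps. Nash's estimate \cite{Nas58} bounds the transition density at time $T_0$ by $C_d(1+(\kappa T_0)^{-d/2})$, for every smooth divergence-free drift, because the drift drops out of the $L^2$ energy identity. The bound passes to the limit and gives the second trajectory. For $\kappa=0$, apply (S) to $\mu\equiv1$. It shows that almost every $x$ is the starting point of a trajectory with $X_{T_0}\notin Z$. \qed

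\section{Proof of Proposition \ref{ci}}\label{s:ci}

We use travelling jets \cite{BCV22} and temporal concentration \cite{CL22}, combined as in \cite{CL23,LRZ25}. No rate of convergence is needed, so we can treat one direction at a time. We may assume that $\mathbb X$ includes a space $L^1_tW^{1,s}$.

\begin{lemma}\label{one}
Let $u,a\in C_c^\infty(I\times\T)$ be a vector field and a function, and let $|\xi|=1$ and $\delta>0$. There are $w,E\in C_c^\infty(I\times\T)$, with $\dv w=0$ and $E$ symmetric, such that
\begin{equation}\label{oneeq}
\partial_tw-\nu\Delta w+\dv(w\otimes w+u\otimes w+w\otimes u-a^2\xi\otimes\xi)=\dv E+\nabla\pi'
\end{equation}
for some $\pi'$, and
\[
\|w\|_{\mathbb X}+\|E\|_{L^1_{t,x}}\le\delta,\qquad \|w\|_{L^2_{t,x}}\le\|a\|_{L^2_{t,x}}+\delta .
\]
\end{lemma}

\begin{proof}
We use a large integer $k$ and a parameter $\eps\to0$. Implicit constants depend on neither, and $o(1)$ refers to $\eps\to0$ with $k$ fixed. Put
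\[
\varphi=\eps^d,\qquad \tau=\varphi^\theta,\qquad \lambda=\big\lceil k^2\big(1+(\varphi/\tau)^{1/2}\big)\big\rceil .
\]

\emph{Step 1: building blocks.} Use orthonormal coordinates $(y_1,y')$ on $\R^d$ with $y_1=\xi\cdot y$. Fix $H_0\in C_c^\infty(\R^d)$ with $\|\Delta'H_0\|_{L^2}=1$. Let $H$ be the $\mathbb Z^d$-periodization of
\[
\eps^{2-d/2}k^{-1/2}H_0\big(y_1/(k\eps),\,y'/\eps\big),
\]
and let $\Psi=\Delta'H$. For small $\eps$, scaling gives $\|\Psi\|_{L^2}=1$ and
\begin{equation}\label{blocks}
\|\nabla'\partial_\xi H\|_{L^2}\les k^{-1},\qquad \varphi^{1/2}\|\Psi^2\|_{L^2}+\varphi^{-1/2}\|\nabla\partial_\xi H\|_{L^1}\les k^{-1/2}.
\end{equation}

Fix $g_0\in C_c^\infty(0,1)$ with $\int g_0^2=1$. Let $g$ be the $1/k$-periodic function equal to $\tau^{-1/2}g_0(kt/\tau)$ on $[0,1/k]$, and let $\Gamma(t)=\int_0^t(g^2-1)$. Then
\[
\|g\|_{L^r(I)}\les\tau^{1/r-1/2},\qquad \|g'\|_{L^1(I)}\les k\tau^{-1/2},\qquad |\Gamma|\le1/k .
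\]
Finally put
\[
y=\lambda\Big(x-\varphi^{-1/2}\xi\int_0^tg\Big),\qquad M=\Psi^2(y)-1 .
\]
The function $M$ has zero spatial mean, $\|M\|_{L^1}\le2$, and $\partial_tM=-\varphi^{-1/2}g\,\partial_\xi M$.

\emph{Step 2: the perturbation.} Let $\mathbb P$ be the projection onto mean-zero divergence-free fields. With $f=\lambda^{-2}agH(y)$, set $w=w_1+w_2+w_3$, where
\[
w_1=\xi\Delta f-\nabla\partial_\xi f,\qquad w_2=\mathbb P(\varphi^{1/2}a^2gM\xi),\qquad w_3=-\Gamma\,\mathbb P(\partial_\xi(a^2)\xi).
\]
The leading part of $w_1$ is $ag(\Psi\xi-\nabla'\partial_\xi H)(y)$. Each derivative that falls on $a$ gains a factor $\eps/\lambda$. By \eqref{blocks},
\begin{equation}\label{L2}
\|w-ag\Psi(y)\xi\|_{L^2_{t,x}}\les k^{-1/2}+o(1).
\end{equation}
The functions $g^2$ and $\Psi^2(y)$ are nonnegative, have mean one, and have periods $1/k$ in $t$ and $1/\lambda$ in $x$ respectively. Hence $\|ag\Psi(y)\|^2_{L^2_{t,x}}=\|a\|^2_{L^2_{t,x}}+O(1/k)$. This gives the $L^2$ bound.

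Clearly $\|w_3\|_{\mathbb X}\les1/k$. For $1<p<\infty$ and $j=0,1$,
\[
\|w_1+w_2\|_{L^r_tW^{j,p}}\le C_k(\lambda/\eps)^j\varphi^{1/p-1/2}\tau^{1/r-1/2}.
\]
For $j=0$ and admissible $L^r_tL^p$, the right side is $C_k$ times a positive power of $\varphi$. For $j=r=1$ and $p=s$, we use $\lambda\tau^{1/2}\le C_k\varphi^{\min(\theta,1)/2}$. The resulting exponent of $\varphi$ is $\frac1s-\frac1d-\frac12(1-\theta)_+>0$.

Admissibility is an open condition, so the case $p=1$ follows from $p>1$. The case $p=\infty$ follows from
\[
\|\cdot\|_{L^\infty}\les\|\cdot\|_{L^P}^{1-d/P}\|\cdot\|_{W^{1,P}}^{d/P}
\]
with $P$ large, since $\lambda/\eps$ grows like a fixed power of $1/\eps$. Thus
\begin{equation}\label{X}
\|w\|_{\mathbb X}\les k^{-1}+o(1).
\end{equation}

\emph{Step 3: the stress.} By \eqref{L2} and \eqref{X}, the symmetric tensors
\[
w\otimes w-a^2g^2\Psi^2(y)\,\xi\otimes\xi,\qquad u\otimes w+w\otimes u,\qquad \nu(\nabla w+\nabla w^T)
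\]
have $L^1_{t,x}$ norms $\les k^{-1/2}+o(1)$. Next,
\[
\partial_tw_1=\dv(\xi\otimes\nabla\partial_tf+\nabla\partial_tf\otimes\xi)-2\nabla\partial_\xi\partial_tf .
\]
The leading term of $\nabla\partial_tf$ is $-\varphi^{-1/2}ag^2(\nabla\partial_\xi H)(y)$, whose $L^1_{t,x}$ norm is $\les k^{-1/2}$ by \eqref{blocks}. The other terms have norm at most $C_k\eps(1+\lambda^{-1}(\varphi/\tau)^{1/2})=o(1)$.

The equations for $\partial_tM$ and $\Gamma'$ show that, up to a gradient,
\[
\partial_t(w_2+w_3)+\dv\big(a^2(g^2\Psi^2(y)-1)\xi\otimes\xi\big)=\Big(bM-\int_{\T}bM\Big)\xi-\dv\big(\Gamma\,\partial_t(a^2)\,\xi\otimes\xi\big),
\]
where $b=g^2\partial_\xi(a^2)+\varphi^{1/2}\partial_t(a^2g)$. The last tensor is $O(1/k)$. Since $M$ has zero mean and period $1/\lambda$, the bilinear antidivergence of \cite[Theorems B.3 and B.4]{CL22} writes the first term as the divergence of a smooth symmetric tensor with
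\[
L^1\text{ norm}\ \les\lambda^{-1}\|b\|_{C^1}\|M\|_{L^1}
\]
at each time. The time integral of this bound is $\les\lambda^{-1}(1+k(\varphi/\tau)^{1/2})\les1/k$.

Adding these tensors gives \eqref{oneeq} with $\|E\|_{L^1_{t,x}}\les k^{-1/2}+o(1)$. All terms vanish outside the time support of $a$. We finish by choosing $k$ large and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ci}]
By \cite[Lemma 4.2]{CL22}, there are finitely many unit vectors $\xi$ and smooth functions $\gamma_\xi$ such that $S=\sum\gamma_\xi^2(S)\,\xi\otimes\xi$ for all symmetric $S$ with $|S-\Id|\le\frac12$. Let $\chi\in C_c^\infty(I;[0,1])$ equal $1$ on the time support of $R$. For $\eta>0$ put
\[
A=2(\eta^2+|R|^2)^{1/2},\qquad a_\xi=\chi A^{1/2}\gamma_\xi(\Id-R/A).
\]
Then $R+\sum a_\xi^2\,\xi\otimes\xi=\chi^2A\,\Id$, whose divergence is a gradient. Also
\[
\sum\|a_\xi\|^2_{L^2_{t,x}}\le C_d\big(\|R\|_{L^1_{t,x}}+\eta|I|\big).
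\]

Apply Lemma \ref{one} to each $a_\xi$ in turn, updating $u$ each time. For any $\delta'>0$ this produces a new smooth solution $(u',R')$ of \eqref{nsr}, compactly supported in $I\times\T$, with
\[
\|R'\|_{L^1_{t,x}}+\|u'-u\|_{\mathbb X}\le\delta',\qquad \|u'-u\|^2_{L^2_{t,x}}\le C_d\|R\|_{L^1_{t,x}}+\delta' .
\]
Repeat this with a sufficiently small, geometrically decreasing sequence of errors $\delta'$. The velocities converge in $\mathbb X\cap L^2_{t,x}$, and the stresses tend to zero in $L^1_{t,x}$. The limit is the required solution.
\end{proof}

\end{document}
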